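\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\newcommand{\B}{\mathbb B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\tT}{\widetilde{\mathcal T}}
\newcommand{\Pts}{\mathsf P}
\newcommand{\uu}{\mathfrak u}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\underline}
\newcommand{\inc}{\mathrm{in}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\End}{End}

\title[Well generated categories which do not embed]
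{Well generated categories which do not embed\\ in compactly generated ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A well generated triangulated category which is algebraic (Porta) or
topological (Heider) is a localization of a compactly generated one. We show
that this fails for well generated categories in general. Over every field,
and for every uncountable regular cardinal $\beta$, we construct a
$\beta$-compactly generated triangulated category which is not even a full
triangulated subcategory of an $\alpha$-compactly generated one, for any
$\alpha<\beta$. The same method gives a small triangulated category which is
not a full triangulated subcategory of any triangulated category with
coproducts.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The theorem of Gabriel and Popescu describes every Grothendieck category as a
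localization of a category of modules. Morita theory for triangulated
categories looks for descriptions of the same kind. Which triangulated
categories are derived categories of ring objects? Which are localizations of
these? The first question leads to compactly generated categories; it was
answered by Keller \cite{Keller} in the algebraic setting and by Schwede and
Shipley \cite{SS} in the topological one. The second leads to Neeman's well
generated categories \cite{Neeman}. These are the categories which are
$\alpha$-compactly generated for some regular cardinal $\alpha$, the case
$\alpha=\aleph_0$ being compact generation.

\medskip
\textbf{Well generated categories.}
Porta \cite[Theorem~5.2]{Porta} proved that an algebraic well generated
category is a localization of the derived category of a DG category. Heider
\cite[Theorem~4.7]{Heider} proved that a topological one is a localization of
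the derived category of a spectral category. The version for presentable
stable $\infty$-categories is due to Lurie \cite[Proposition~1.4.4.9]{Lurie}.
Each of these theorems assumes a model. Since the derived categories in
question are compactly generated, they share a conclusion which makes sense
without a model, and one is led to the following question.
\begin{quote}
\emph{Is every well generated triangulated category a localization of a
compactly generated one?}
\end{quote}
A positive answer would remove the hypothesis `topological' from Heider's
theorem as far as this is conceivable. It would say that Neeman's hierarchy
collapses, up to localization, to its first level. To our knowledge the
question has remained open.

Our main result, Theorem~\ref{main}, says that the answer is no, and that the
hierarchy does not collapse at any level. \emph{For every field $k$ and every
uncountable regular cardinal $\beta$, there is a $k$-linear $\beta$-compactly
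generated category which has no fully faithful triangulated functor to an
$\alpha$-compactly generated category with $\alpha<\beta$.} The bound on
$\alpha$ is clearly optimal. The target need not have a model or be
$k$-linear, and the functor need not have an adjoint or preserve coproducts.
For $\beta=\aleph_1$ we get a well generated category which cannot be reached
from compactly generated categories by any succession of localizations and
passages to localizing subcategories (Corollary~\ref{cormain}).

\medskip
\textbf{Small categories.}
Triangulated categories without models were found by Muro, Schwede and
Strickland \cite{MSS} over $\mathbb Z/4$, and by Rizzardo and Van den Bergh
\cite{RV} over fields of characteristic zero. D\'iaz Cabrera and Muro
\cite{DM} gave a pretriangulated example over every algebraically closed
field, for which He and Le \cite{HL} verified the octahedral axiom. These
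results do not decide the question above, since there the ambient category is
not required to have a model either. Our method strengthens them as well.
\emph{Over every field there is a small triangulated category which has no
fully faithful triangulated functor to any triangulated category with
coproducts} (Theorem~\ref{small}). In particular, not every small triangulated
category is a full triangulated subcategory of the compact objects of a
compactly generated one.

\medskip
\textbf{Methods.}
In Section~1 we take a homotopy category of complexes over the dual numbers
and deform the endomorphism ring of the free module of rank one, so that two
commuting endomorphisms cease to commute. The result is still triangulated.
The treatment of contractible triangles in the proof is taken from \cite{MSS},
and Hochschild classes of polynomial rings are also the source of the examples
in \cite{RV}. We work with sheaves on a complete Boolean algebra.

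In Section~2 we show that a triangulated category with coproducts which
contains the deformed category must have morphisms into coproducts with many
non-zero components. The proof combines a configuration of Dowling's type
\cite{Dowling} with Kuratowski's free set argument \cite{Kur}. The idea of
using free sets to pass from an obstruction for a finite diagram to an
obstruction for a single large object comes from the work of Gillibert and
Wehrung \cite{GW} on lattices. In Section~3, a diagonal argument in the style
of Chase \cite{Chase} shows that such morphisms are incompatible with small
generators.

\medskip
\textbf{Terminology and conventions.}
We follow \cite[Chapter~1]{Neeman} for candidate triangles, their homotopies
and their mapping cones. By \cite[Theorem~1.8]{Neeman91}, the axioms (TR3) and
(TR4) may together be replaced by the following one.
\begin{itemize}
\item[(MC)] Every commutative square between the first maps of two exact
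triangles extends to a morphism of triangles whose mapping cone is exact.
\end{itemize}
We use that homotopic morphisms have isomorphic mapping cones, that direct
summands and coproducts of exact triangles are exact, and that idempotents
split in a triangulated category with coproducts. An \emph{embedding} is a
fully faithful triangulated functor. We call $\cT$ a \emph{localization} of
$\cS$ if there is a triangulated functor $\cS\to\cT$ with a fully faithful
right adjoint. This adjoint is then an embedding.

The letters $\alpha,\beta$ denote infinite regular cardinals. An object is
\emph{$\alpha$-small} if each morphism from it to a coproduct factors through
a subcoproduct with fewer than $\alpha$ terms. We use Krause's form of
Neeman's definition (\cite{Krause}, \cite[Definition~2.1]{Porta}). A
triangulated category $\cT$ with coproducts is \emph{$\alpha$-compactly
generated} if it has a set $\mathcal G$ of objects, closed under
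(de-)suspensions, with the following properties.
\begin{itemize}
\item[(G1)] If $\cT(C,M)=0$ for all $C\in\mathcal G$, then $M=0$.
\item[(G2)] The morphisms $m$ such that $\cT(C,m)$ is surjective for all
$C\in\mathcal G$ are closed under coproducts.
\item[(G3)] The objects of $\mathcal G$ are $\alpha$-small.
\end{itemize}

\section{A deformation of a homotopy category}

\subsection{Sheaves on a complete Boolean algebra}

Fix a field $k$ and let $K=k(x,y)$. Let $R=K\oplus K\eps$ be the $k$-algebra in
which $\eps$ is central, $\eps^2=0$, and the product of $a,a'\in K$ is
\[
aa'+\eps\,\frac{\partial a}{\partial x}\,\frac{\partial a'}{\partial y}.
\]
Associativity follows from the Leibniz rule. We write $a\mapsto\bar a$ for the
reduction $R\to K$. Elements with non-zero reduction are units, and
\begin{equation}\label{comm}
x'y'-y'x'=\eps\neq0\qquad\text{for all lifts $x',y'\in R$ of $x,y$.}
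\end{equation}
The undeformed ring of dual numbers is denoted by $K[\eps]$.

Let $\B\neq0$ be a complete Boolean algebra. A \emph{partition} is a family of
pairwise disjoint elements with join $1$. We say that $\B$ satisfies the
\emph{$\beta$-chain condition} if it has no $\beta$ pairwise disjoint non-zero
elements. A \emph{sheaf} is a presheaf $M$ on $\B$ with
$M(\bigvee b_i)=\prod M(b_i)$ for all disjoint families. Sheaves of modules
over a ring form a Grothendieck category. Every cover has a disjoint
refinement, so local lifts can be glued, and epimorphisms are surjective on
sections. Each $b\in\B$ acts on all sheaves as a natural idempotent, and
$M=\coprod b_iM$ for each partition $(b_i)$.

Let $\ul A$ be the constant sheaf with value $A$. Its global sections
$\Gamma(A)$ are the \emph{step functions}: an element is given by a partition
and a value in $A$ on each of its members. The functor $\Gamma$ is exact on
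abelian groups.

For $\Lambda=R$ or $K[\eps]$, call a sheaf of right $\Lambda$-modules
\emph{free} if it is a coproduct of sheaves $b\ul\Lambda$. Free sheaves are
projective, because $b\ul\Lambda$ represents $M\mapsto M(b)$. Put
$\bar P=P/P\eps$. A morphism $\varphi$ of free sheaves is \emph{split} if
$\varphi=\varphi\varphi'\varphi$ for some $\varphi'$.

\begin{lemma}\label{sheaves}
\leavevmode
\begin{enumerate}
\item[(i)] Every sheaf of $K$-vector spaces is a coproduct of sheaves
$b\ul K$, and each of its subsheaves is a direct summand.
\item[(ii)] Reduction from free sheaves to sheaves of $K$-vector spaces is
full and essentially surjective, and it reflects isomorphisms. A morphism
$P\to Q$ with zero reduction is $\eps\psi$ for a unique
$\psi:\bar P\to\bar Q$.
\item[(iii)] Direct summands of free sheaves are free. Hence the split
morphisms are those isomorphic to
$\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$.
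\item[(iv)] Every morphism $\bar P\to\bar Q$ has a split lift.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U\subset V$ be sheaves of vector spaces. Choose a maximal set of sections
$v_i\in V(b_i)$, $b_i\ne0$, such that $U\oplus\coprod b_i\ul K\to V$ is a
monomorphism, and let $U'$ be its image. Suppose $v\in V(b)$ is not in
$U'(b)$. There is a largest $a\le b$ with $v|_a\in U'(a)$, and the restriction
of $v$ to $b\wedge\neg a$ could be added to our set. So $U'=V$, which gives
(i).

Fullness in (ii) follows from projectivity, and essential surjectivity from
(i). The other claims follow from the exact sequence
$0\to\bar P\xrightarrow{\eps}P\to\bar P\to0$. A direct summand $N$ of a free
sheaf has such an exact sequence too. Hence a lift $P\to N$ of an isomorphism
$\bar P\cong\bar N$, with $P$ free, is invertible. This gives (iii). For (iv),
bring the morphism into diagonal form by (i), and lift the summands and the
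isomorphisms by (ii).
\end{proof}

\subsection{The category $\cT(\B)$}

Let $\cC$ be the homotopy category of unbounded complexes of free sheaves of
$K[\eps]$-modules. It is a $K$-linear triangulated category with coproducts.
Modulo $\eps$, a complex is the sum of a complex with zero differential and
the cone of an identity map. Chain maps to or from such a cone are given by
arbitrary graded maps, so they lift, and this summand splits off already over
$K[\eps]$. We may thus restrict $\cC$ to the complexes $(V[\eps],\eps d)$,
where $V$ is a graded sheaf of $K$-vector spaces and $d:V\to V$ is any map of
degree one. We denote this object by $(V,d)$ or $V$. A morphism $V\to W$ is
represented by $f_0+\eps f_1$ with $f_0d=df_0$, and the null-homotopic maps are
those of the form $\eps(dh+hd)$. In particular, $f_0$ depends only on the
homotopy class, and it induces a map on
\[
\mu V=\ker d/(\ker d\cap\im d).
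\]
So $\mu$ is a functor from $\cC$ to graded sheaves of vector spaces. It
commutes with shifts and coproducts. Choose a complement $U$ of
$\ker d\cap\im d$ in $\ker d$, and a complement of $U$ in $V$ which contains
$\im d$. This exhibits $(U,0)\cong(\mu V,0)$ as a direct summand of $(V,d)$.

It follows that every $\psi:\mu V\to\mu W$ is induced by a graded map
$\psi':V\to W$ with $d\psi'=0=\psi'd$. Let $\widehat\psi\in\cC(V,W)$ be the
class of $\eps\psi'$.

\begin{lemma}\label{hat}
The class $\widehat\psi$ is well defined and additive in $\psi$. We have
$\mu(\widehat\psi)=0$, and
\[
f\,\widehat\psi=\widehat{\mu(f)\psi},\qquad
\widehat\psi\,f=\widehat{\psi\mu(f)}
\]
for composable morphisms $f$ of $\cC$.
\end{lemma}

\begin{proof}
Suppose $\psi'$ induces zero, and let $e$ be the projection of $V$ onto $U$.
The image of $\psi'e$ lies in $\im d$, so $\psi'e=dh$ with $h=he$, and then
$hd=0$. The map $\psi'(1-e)$ vanishes on $\ker d$ and has image in $\ker d$, so
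it equals $h'd$ with $dh'=0$. Thus $\psi'=d(h+h')+(h+h')d$, and $\widehat\psi$
is well defined. The formulas hold because $f_0\psi'$ and $\psi'f_0$ are again
annihilated by $d$ on both sides.
\end{proof}

\begin{defn}
An object of $\tT$ is a pair $(V,P)$, where $V\in\cC$ and $P$ is a graded free
sheaf of $R$-modules, together with an identification $\bar P=\mu V$. A
morphism $(V,P)\to(W,Q)$ is a pair $(f,\varphi)$ of morphisms with
$\mu(f)=\bar\varphi$. We call $f$ the $\cC$-component and $\varphi$ the
$R$-component. By Lemma~\ref{hat}, the morphisms $(\widehat\psi,-\eps\psi)$
form an ideal. We define $\cT(\B)$ to be the quotient of $\tT$ by this ideal.
\end{defn}

Both categories are additive and $k$-linear, with the suspension $\Sigma$ given
by shifting both components. Idempotents split in $\tT$, since they split in
both components. Lemma~\ref{sheaves} has the following consequences, which we
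use without comment. Every object or morphism of $\cC$ is a $\cC$-component.
A morphism $(f,0)$ vanishes in $\cT(\B)$ only if $f=0$. Every morphism of
$\cT(\B)$ has a representative whose $R$-component is split.

\subsection{The triangulation}

A candidate triangle in $\tT$ is \emph{reduced} if its $\cC$-component is exact
and its three $R$-components are zero. We use the same word for its image in
$\cT(\B)$. A triangle in $\cT(\B)$ is called \emph{exact} if it is isomorphic
to the direct sum of a reduced and a contractible triangle.

\begin{lemma}\label{gauss}
Let $\Delta$ be a candidate triangle in $\tT$ whose $\cC$-component is exact
and whose three $R$-components are split. Then $\Delta$ becomes exact in
$\cT(\B)$.
\end{lemma}

\begin{proof}
Let $m:M\to N$ be the first map of $\Delta$. Its $R$-component is the sum of
the identity of some $P$ and a zero map. Put $E=((\bar P,0),P)$. Since
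$(\mu V,0)$ is a summand of $V$ for every $V\in\cC$, the inclusion of $P$ and
the projection onto $P$ extend to morphisms $j:E\to M$ and $r:N\to E$. The
composite $rmj$ has the form $(1+\eps f_1,1)$. It is invertible, so we may
assume that it is the identity. Then $(j,mj,0)$ and $(rm,r,0)$ exhibit the
contractible triangle $E\xrightarrow{1}E\to0\to\Sigma E$ as a direct summand of
$\Delta$. The complement still satisfies the hypotheses, and its first
$R$-component is zero. Treating the other two maps in the same way leaves a
reduced triangle.
\end{proof}

\begin{lemma}\label{homexact}
The functors $\cT(\B)(N,-)$ and $\cT(\B)(-,N)$ take exact triangles to long
exact sequences.
\end{lemma}

\begin{proof}
This is clear for contractible triangles. Let $(f,0)$ and $(g,0)$ be
consecutive maps in a reduced triangle, and let $m=(m',\varphi)$ satisfy
$(g,0)m=0$. Then $gm'=0$, so $m'$ factors through $f$ and $\mu(m')=0$. Hence
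$\varphi=\eps\psi$, and $m=(m'+\widehat\psi,0)$ in $\cT(\B)$. As $\mu(g)=0$, we
have $g(m'+\widehat\psi)=0$, so $m'+\widehat\psi=fn$ for some $n$ in $\cC$. Any
morphism with $\cC$-component $n$ is a factorization of $m$ through $(f,0)$.
The contravariant case is dual.
\end{proof}

\begin{prop}\label{triang}
With these exact triangles, $\cT(\B)$ is a triangulated category.
\end{prop}

\begin{proof}
Exact triangles are closed under isomorphisms and under rotation in both
directions, and they include the triangles $M\xrightarrow{1}M\to0\to\Sigma M$.

Let $(f,\varphi):(V,P)\to(W,Q)$ be a morphism with $\varphi$ split. Write
$P=P_1\oplus P_2$ and $Q=P_1\oplus Q_2$ with $\varphi=1\oplus0$, and complete
$f$ to an exact triangle $(f,g,h)$ in $\cC$ with third object $W'$. Lift a
decomposition $\mu W'=\im\mu(g)\oplus U$ to a free sheaf $Q_1'\oplus Q_2'$.
Then $\mu(g)$ has a split lift whose only non-zero block is $Q_2\to Q_1'$, and
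$\mu(h)$ has a split lift whose only non-zero block is $Q_2'\to\Sigma P_2$.
This gives a candidate triangle on $(f,\varphi)$, which is exact by
Lemma~\ref{gauss}.

It remains to verify (MC). Let $(m_1,m_2)$ be a commutative square from an
exact triangle $\Delta=(f,g,h)$ to an exact triangle $\Delta'=(f',g',h')$.

Suppose first that both are reduced. Represent $m_1$ and $m_2$ by pairs with
split $R$-components. Their $\cC$-components form a commutative square in
$\cC$. Extend it by (MC) in $\cC$, and give the third map a split
$R$-component. This is a morphism of candidate triangles in $\tT$. Its mapping
cone has an exact $\cC$-component, and its $R$-components have the form
$\left(\begin{smallmatrix}0&0\\ \varphi&0\end{smallmatrix}\right)$ with
$\varphi$ split. So the mapping cone is exact by Lemma~\ref{gauss}.

The remaining cases are handled as in the proof of \cite[Theorem~1]{MSS}. If
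$\Delta$ is contractible, write the identity of its second object as
$\rho g+f\sigma$. By Lemma~\ref{homexact} there is $n$ with
$h'n=(\Sigma m_1)h$, and $m_3=n+(g'm_2-ng)\rho$ extends the square to a
morphism of triangles. The case of a contractible $\Delta'$ is dual. In
general, decompose $\Delta$ and $\Delta'$ into reduced and contractible parts,
and extend the four blocks of the square separately. Three of the resulting
blocks have contractible source or target, so they are null-homotopic. The
mapping cone is therefore isomorphic to the sum of a contractible triangle and
the mapping cone of the fourth block. We have seen that the latter can be made
exact.
\end{proof}

\subsection{Generators and constant objects}

Coproducts formed in both components are coproducts in $\tT$ and in $\cT(\B)$.
The elements of $\B$ act on $\cT(\B)$ as central idempotents, and
$M=\coprod b_iM$ for every partition $(b_i)$. So morphisms can be \emph{glued}:
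\begin{equation}\label{glue}
\cT(\B)(M,N)=\prod\nolimits_i\,b_i\,\cT(\B)(M,N).
\end{equation}

\begin{prop}\label{gen}
If $\B$ satisfies the $\beta$-chain condition, then $\cT(\B)$ is
$\beta$-compactly generated.
\end{prop}

\begin{proof}
Let $F$ consist of $\ul K$ in each degree $n\ge0$, with $d$ the identity. Then
$\mu F=0$, so $(F,0)$ is an object of $\cT(\B)$. For a morphism
$f_0+\eps f_1:F\to V$, the map $f_0$ is freely determined by its component in
degree zero, and the equation $f_1=dh+hd$ can be solved degree by degree. Hence
\[
\cT(\B)\bigl(\Sigma^{-n}(F,0),(V,P)\bigr)=V^n(1)
\]
naturally. We take the shifts of $(F,0)$ as generators. Condition (G1) is
clear. Condition (G2) holds because a map of sheaves is surjective on global
sections if and only if it is an epimorphism. Finally, a section of a coproduct
of sheaves lies in a finite subcoproduct on each member of some partition. By
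the chain condition it lies in a subcoproduct with fewer than $\beta$ terms.
This is (G3).
\end{proof}

For $\B=\{0,1\}$, sheaves are just modules. Let $\cT_0\subset\cT(\{0,1\})$ be
the essentially small triangulated subcategory given by the pairs $(V,P)$ with
$V$ of finite total dimension. For any $\B$, passing to constant sheaves is a
triangulated functor $\cT_0\to\cT(\B)$, $M\mapsto\ul M$. We have
\begin{equation}\label{const}
\cT(\B)(\ul M,\ul N)=\Gamma(\cT_0(M,N)),
\end{equation}
compatibly with composition. Indeed, these morphism groups are obtained from
groups of finite matrices by taking kernels and cokernels, and $\Gamma$ is
exact.

We need three objects of $\cT_0$. Let $X$, $Y$ and $Z$ be the complexes
\[
K[\eps],\qquad K[\eps]\xrightarrow{\eps}K[\eps],\qquad
K[\eps]\xrightarrow{\eps}K[\eps]\xrightarrow{\eps}K[\eps],
\]
placed in the degrees $\{0\}$, $\{-1,0\}$ and $\{-1,0,1\}$. Then $\mu X=K$ and
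$\mu Y=\mu Z=0$. We denote the objects $(X,R)$, $(Y,0)$ and $(Z,0)$ of $\cT_0$
by the same letters. The field $K$ acts on $Y$ and $Z$. On the other hand,
$(f_0+\eps f_1,\varphi)\mapsto\varphi+\eps f_1$ identifies $\End_{\cT_0}(X)$
with $R$. Let $\delta:X\to Y$ be the inclusion, let $f:Z\to Y$ be the
projection, and let $g:Y\to X$ be multiplication by $\eps$ in degree zero.

\begin{lemma}\label{XYZ}
The following hold in $\cT_0$.
\begin{enumerate}
\item[(i)] There are exact triangles
\[
Z\xrightarrow{f}Y\xrightarrow{g}X\xrightarrow{h}\Sigma Z,\qquad
X\xrightarrow{\eps}X\xrightarrow{\delta}Y\to\Sigma X.
\]
For $a\in R$ we have $f\bar a=\bar af$, $ag=g\bar a$ and $ha=(\Sigma\bar a)h$.
\item[(ii)] $\cT_0(X,Y)$ is one-dimensional over $K$ with basis $\delta$, and
$g\delta=\eps$.
\item[(iii)] $gm=0$ for every morphism $m:\Sigma Z\to Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the $K$-linear category $\cC$, the triangles in (i) come from the degreewise
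split sequences $\Sigma^{-1}X\to Z\to Y$ and $X\to Y\to\Sigma X$. All their
maps are annihilated by $\mu$, so they define reduced triangles. Part (ii) is
immediate from the description of morphisms in $\cC$. For (iii), note that
$\Sigma Z$ lies in degrees $-2,-1,0$, while $Y$ vanishes in degree $-2$. A map
$f_0:\Sigma Z\to Y$ commuting with $d$ is therefore zero. So $m$ and $g$ are
both multiples of $\eps$.
\end{proof}

\section{Grids}

\subsection{A configuration which does not lift}

Let $e_1,e_2,e_3$ be the standard basis of $K^3$ and let $A=\{1,x,y,xy\}$. Let
$\Pts$ be a set of $15$ \emph{points}, indexing the vectors $e_i$ and
$e_i-e_ja$ with $i<j$ and $a\in A$. We write $v_p$ for the vector with index
$p$. The \emph{lines} are the three-element subsets of $\Pts$ which correspond
to the triples
\[
\{e_i,\ e_j,\ e_i-e_ja\}\qquad\text{and}\qquad
\{e_1-e_2a,\ e_2-e_3c,\ e_1-e_3ac\},
\]
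where $a,c,ac\in A$. For each line $l$ we fix non-zero scalars $a_{lp}\in K$
with
\begin{equation}\label{rel}
\sum_{p\in l}v_pa_{lp}=0 .
\end{equation}

\begin{lemma}\label{config}
There are no lifts $w_p\in R^3$ of the $v_p$ and $a'_{lp}\in R$ of the $a_{lp}$
such that $\sum_{p\in l}w_pa'_{lp}=0$ for all lines $l$.
\end{lemma}

\begin{proof}
Suppose there are. The lifts $w_1,w_2,w_3$ of $e_1,e_2,e_3$ form a basis of the
right module $R^3$. The lines of the first kind show that the lift of
$e_i-e_ja$ equals $w_i-w_ja_{ij}$, up to a unit on the right, for some lift
$a_{ij}$ of $a$. Comparing coefficients for the lines of the second kind gives
\[
c_{23}\,a_{12}=(ac)_{13}\qquad\text{whenever }a,c,ac\in A.
\]
In particular $c_{23}1_{12}=c_{13}=1_{23}c_{12}$. Put $a'=1_{12}^{-1}a_{12}$,
which is a lift of $a$. Then $(ac)_{13}=1_{23}1_{12}\,c'a'$. Taking
$(a,c)=(x,y)$ and $(a,c)=(y,x)$, we find $x'y'=y'x'$. This contradicts
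\eqref{comm}.
\end{proof}

Let $\lambda$ be an infinite cardinal and let $\kappa=\lambda^{+14}$ be its
$14$th successor. A \emph{labelling} of a subset of $\Pts$ is a function from
this subset to $\kappa$. The next lemma is a form of Kuratowski's theorem
\cite{Kur}.

\begin{lemma}\label{free}
For each labelling $t$ of a line, let $\Phi(t)\subset\kappa$ be a set with
fewer than $\lambda$ elements. Then there is a labelling $s$ of $\Pts$ such
that $s(p)\notin\Phi(s|_l)$ for all lines $l$ and all $p\notin l$.
\end{lemma}

\begin{proof}
Number the points $p_0,\dots,p_{14}$. We choose $s(p_i)<\lambda^{+i}$ by
descending induction on $i$. Consider the labellings $t$ of lines not
containing $p_i$ which satisfy $t(p_j)=s(p_j)$ for $j>i$ and
$t(p_j)<\lambda^{+j}$ for $j<i$. There are at most $\lambda^{+(i-1)}$ of them
if $i>0$, and finitely many if $i=0$. So the union of their sets $\Phi(t)$ has
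fewer than $\lambda^{+i}$ elements. Choose $s(p_i)$ outside this union.
\end{proof}

\subsection{Morphisms into coproducts}

We keep $\lambda$ and $\kappa$, and we fix a complete Boolean algebra $\B$ with
an ultrafilter $\uu$. A step function \emph{vanishes at $\uu$} if it is zero on
some $b\in\uu$.

\begin{defn}
A \emph{grid} in a triangulated category $\cU$ consists of the following data.
\begin{enumerate}
\item[(i)] A triangulated functor $\Theta:\cT_0\to\cU$.
\item[(ii)] Commuting idempotent endomorphisms $\theta_{p\gamma}$ of the
triangulated functor $\Theta$, for $p\in\Pts$ and $\gamma<\kappa$, with
$\theta_{p\gamma}\theta_{p\gamma'}=0$ for $\gamma\ne\gamma'$. For each
labelling $t$, the idempotent $\prod_{p\in\dom t}\theta_{p,t(p)}$ is required
to split. Its image is a triangulated functor $\Theta_t$.
\item[(iii)] For each labelling $s$ of $\Pts$, additive isomorphisms
\[
\cU(\Theta_sM,\Theta_sN)\cong\Gamma(\cT_0(M,N))
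\]
which respect composition and take $\Theta_s(m)$ to the constant function $m$.
\end{enumerate}
\end{defn}

We write $\Theta_{p\gamma}$ for $\Theta_t$ if $t$ is the labelling
$p\mapsto\gamma$ of a single point. Suppose that $G:\cU\to\cS$ is an embedding
into a triangulated category with coproducts, and consider a point $p$ and a
morphism
\begin{equation}\label{d}
d:G\Theta X\longrightarrow\coprod_{\gamma<\kappa}G\Theta_{p\gamma}Y .
\end{equation}
Its components $\pr_\gamma d$ have the form $G(d_\gamma)$. For a labelling $s$
of $\Pts$ with $s(p)=\gamma$, let $d^s\in\Gamma(\cT_0(X,Y))$ be the composite
\[
\Theta_sX\longrightarrow\Theta X\xrightarrow{\ d_\gamma\ }\Theta_{p\gamma}Y
\longrightarrow\Theta_sY .
\]
We call $\gamma$ \emph{active} for $d$ if, for some such $s$, the function
$d^s$ does not vanish at $\uu$.

\begin{prop}\label{grid}
In this situation, there are a point $p$ and a morphism \eqref{d} with at least
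$\lambda$ active indices.
\end{prop}

\begin{proof}
Suppose not. We will construct lifts as in Lemma~\ref{config}.

Write $M_t=G\Theta_tM$, and denote the images of a morphism of $\cT_0$ under
these functors by the same letter. If $t'$ extends $t$, there is an inclusion
$\iota:M_{t'}\to M_t$. For a labelling $s$ of $\Pts$, let $\pi:M_t\to M_s$ be
the inclusion into $G\Theta M$ followed by the projection. It is zero unless
$s$ extends $t$. These maps are natural in $M$ and compatible with $\Sigma$. We
also regard $v_p$ as a morphism $Y\to Y^3$ or $Z\to Z^3$. Choose lifts
$\tilde a_{lp}\in R$ of the $a_{lp}$.

\smallskip
\emph{Step 1: a large triangle.} In $\cS$, form
\[
\mathbf Z=\coprod_{p,\gamma}Z_{p\gamma}\ \amalg\ \coprod_tY_t,\qquad
\mathbf Y=\coprod_{p,\gamma}Y_{p\gamma},
\]
where $t$ runs through all labellings of lines. We write $\inc$ for the
inclusions of summands. Let $\mathbf f:\mathbf Z\to\mathbf Y$ be
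$\inc_{p\gamma}f$ on $Z_{p\gamma}$, and let it be
$\sum_{p\in l}\inc_{p,t(p)}\,\iota\,a_{lp}$ on $Y_t$ if $t$ labels $l$. Choose
an exact triangle
\[
\mathbf Z\xrightarrow{\mathbf f}\mathbf Y\xrightarrow{\mathbf g}\mathbf X
\xrightarrow{\mathbf h}\Sigma\mathbf Z .
\]
By (TR3) there are morphisms $\chi_{p\gamma}:X_{p\gamma}\to\mathbf X$ with
\[
\chi_{p\gamma}\,g=\mathbf g\,\inc_{p\gamma},\qquad
\mathbf h\,\chi_{p\gamma}=(\Sigma\inc_{p\gamma})\,h .
\]

\smallskip
\emph{Step 2: error terms.} For a labelling $t$ of a line $l$, put
\begin{align*}
\chi_t&=\sum_{p\in l}\chi_{p,t(p)}\,\iota\,\tilde a_{lp}
 \ :\ X_t\to\mathbf X,\\
\xi_t&=\sum_{p\in l}\inc_{p,t(p)}\,\iota\,a_{lp}-\inc_t\,f
 \ :\ Z_t\to\mathbf Z .
\end{align*}
We have $\mathbf f\xi_t=0$, so $\Sigma\xi_t=\mathbf h\zeta_t$ for some
$\zeta_t:\Sigma Z_t\to\mathbf X$. Lemma~\ref{XYZ}(i) and $(\Sigma f)h=0$ give
$\mathbf h\chi_t=(\Sigma\xi_t)h=\mathbf h\zeta_th$. Hence there is
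$d_t:X_t\to\mathbf Y$ with
\begin{equation}\label{error}
\chi_t-\zeta_th=\mathbf g\,d_t .
\end{equation}
For each point $p$, the composite
\[
d_{tp}:G\Theta X\longrightarrow X_t\xrightarrow{\ d_t\ }\mathbf Y
\longrightarrow\coprod_\gamma Y_{p\gamma}
\]
is a morphism as in \eqref{d}. Let $\Phi(t)$ be the set of indices which are
active for one of these $15$ morphisms. By assumption it has fewer than
$\lambda$ elements. Choose $s$ as in Lemma~\ref{free}, and put
$d_{lp}=(d_{s|_l,\,p})^s$. Then
\begin{equation}\label{vanish}
d_{lp}\ \text{ vanishes at $\uu$ whenever }p\notin l .
\end{equation}

\smallskip
\emph{Step 3: projection to the labelling $s$.} Let
$\pi_Y:\mathbf Y\to Y_s^3$ be $v_p\pi$ on $Y_{p\gamma}$. Let
$\pi_Z:\mathbf Z\to Z_s^3$ be $v_p\pi$ on $Z_{p\gamma}$ and zero on the $Y_t$.
By \eqref{rel} we have $\pi_Y\mathbf f=f^3\pi_Z$ and $\pi_Z\xi_t=0$, where
$f^3$ denotes the sum of three copies of $f$. By (TR3) there is
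$\pi_X:\mathbf X\to X_s^3$ with
\[
\pi_X\,\mathbf g=g^3\pi_Y,\qquad h^3\pi_X=(\Sigma\pi_Z)\,\mathbf h .
\]
Put $w_p=\pi_X\,\chi_{p,s(p)}\,\iota:X_s\to X_s^3$. Then
\begin{equation}\label{w}
w_p\,g=g^3v_p .
\end{equation}
Now let $t=s|_l$ for a line $l$. We have
$h^3\pi_X\zeta_t=\Sigma(\pi_Z\xi_t)=0$, so
$\pi_X\zeta_t\iota:\Sigma Z_s\to X_s^3$ factors through $g^3$. Since $G$ is
full, Lemma~\ref{XYZ}(iii) shows that this morphism is zero. Moreover,
$\pi_Y=\sum_pv_p\,\pi\,\pr_{p,s(p)}$, as one checks on each summand. Composing
\eqref{error} with $\pi_X$ and with $\iota:X_s\to X_t$ therefore gives
\begin{equation}\label{key}
\sum_{p\in l}w_p\,\tilde a_{lp}=\sum_{p\in\Pts}g^3\,v_p\,d_{lp}.
\end{equation}

\smallskip
\emph{Step 4: conclusion.} As $G$ is fully faithful, \eqref{w} and \eqref{key}
are equations between finitely many step functions. By \eqref{vanish}, there is
a non-zero element of $\B$ on which all of these functions are constant and on
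which $d_{lp}=0$ for $p\notin l$. Their values there are vectors $w_p\in R^3$
and, by Lemma~\ref{XYZ}(ii), morphisms $d_{lp}=c_{lp}\delta$ with
$c_{lp}\in K$. Equation \eqref{w} says that $w_p$ lifts $v_p$. Since
$g\delta=\eps$, equation \eqref{key} becomes
\[
\sum_{p\in l}w_p\,(\tilde a_{lp}-\eps c_{lp})=0 .
\]
This contradicts Lemma~\ref{config}.
\end{proof}

\section{The non-embedding theorems}

\subsection{The main theorem and the strategy of proof}

\begin{thm}\label{main}
Let $k$ be a field and let $\beta$ be an uncountable regular cardinal. There is
a $k$-linear $\beta$-compactly generated triangulated category which has no
embedding into an $\alpha$-compactly generated triangulated category for any
regular $\alpha<\beta$.
\end{thm}

\begin{cor}\label{cormain}
Over every field there is an $\aleph_1$-compactly generated triangulated
category which is not a localization of a compactly generated one. It cannot be
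obtained from a compactly generated category by finitely many steps, each of
which passes to a localization or to a full triangulated subcategory.
\end{cor}

\begin{proof}
Each such step produces a category which embeds into the previous one.
\end{proof}

The proof of Theorem~\ref{main} compares two properties of $\B$. The chain
condition makes $\cT(\B)$ well generated, by Proposition~\ref{gen}. An
embedding into an $\alpha$-compactly generated category will force $\B$ to have
an ultrafilter of the following kind.

\begin{defn}
An ultrafilter $\uu$ on $\B$ is \emph{$\alpha$-bounded} if for every partition
$(b_i)_{i\in I}$ there is $I_0\subset I$ with $|I_0|<\alpha$ and
$\bigvee_{i\in I_0}b_i\in\uu$.
\end{defn}

It then remains to find a Boolean algebra with the $\alpha^+$-chain condition
and without such ultrafilters.

\subsection{Proof of the main theorem}

\begin{prop}\label{chase}
Let $\cS$ be a triangulated category with coproducts which has a set of
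$\alpha$-small objects satisfying \textup{(G1)}. If there is an embedding
$G:\cT(\B)\to\cS$, then $\B$ has an $\alpha$-bounded ultrafilter.
\end{prop}

\begin{proof}
There are an $\alpha$-small object $C$ and a non-zero morphism
$u:C\to G\ul X$. We may assume that $G(\delta)u\ne0$. Indeed, if
$G(\delta)u=0$, then $u=G(\eps)u'$ by the second triangle in
Lemma~\ref{XYZ}(i). If also $G(\delta)u'=0$, then $u$ would factor through
$G(\eps^2)=0$. So we can replace $u$ by $u'$.

The $b\in\B$ with $G(b\delta)u=0$ form a proper ideal. Choose an ultrafilter
$\uu$ disjoint from it. Then
\begin{equation}\label{detect}
G(m)u\ne0\quad\text{for every }m:\ul X\to\ul Y
\text{ which does not vanish at }\uu .
\end{equation}
To see this, write $m=c\delta$ with $c\in\Gamma(K)$, using \eqref{const}. The
function $c$ is invertible on some $b\in\uu$, so $b\delta$ factors through $m$.

We claim that $\uu$ is $\alpha$-bounded. Let $(b_i)_{i\in I}$ be a partition.
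Choose a regular cardinal $\lambda$ larger than $|I|$ and $|\Gamma(K)|$, and
let $\kappa=\lambda^{+14}$. Define a grid in $\cT(\B)$ by
\[
\Theta M=\coprod_{s:\Pts\to\kappa}\ul M ,
\]
where $\theta_{p\gamma}$ projects onto the summands with $s(p)=\gamma$. Here
$\Theta_sM=\ul M$, and part (iii) of the definition is \eqref{const}.
Proposition~\ref{grid} provides a morphism $d$ as in \eqref{d} with at least
$\lambda$ active indices. For each of them choose a labelling $s$ which
witnesses that it is active. The resulting $d^s$ take fewer than $\lambda$
values, so one value $m$ occurs $\lambda$ times. We thus find distinct indices
$\gamma_i$, $i\in I$, and morphisms
\[
j_i:\ul X\to\Theta X,\qquad r_i:\Theta_{p\gamma_i}Y\to\ul Y
\]
such that $r_i\,d_{\gamma_i}\,j_i=m$ for all $i$, where $m$ does not vanish at
$\uu$.

By \eqref{glue} there is $j:\ul X\to\Theta X$ with $b_ij=b_ij_i$ for all $i$.
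As $C$ is $\alpha$-small, $d\,G(j)\,u$ factors through a subcoproduct with
fewer than $\alpha$ indices. Let $I_0$ be the set of $i$ for which $\gamma_i$
is one of these indices. Define
\[
r:\coprod_\gamma G\Theta_{p\gamma}Y\longrightarrow G\ul Y
\]
to be $G(b_ir_i)$ on the summand $\gamma_i$ for $i\notin I_0$, and zero on all
other summands. Since $G$ is full, $r\,d\,G(j)=G(m')$ for some
$m':\ul X\to\ul Y$. By construction $G(m')u=0$, so $m'$ vanishes at $\uu$ by
\eqref{detect}.

For $i\notin I_0$ we have $G(b_i)\,r=G(b_ir_i)\,\pr_{\gamma_i}$, because the
$b_i$ are disjoint. Hence
\[
b_im'=b_i\,r_i\,d_{\gamma_i}\,j=b_i\,r_i\,d_{\gamma_i}\,j_i=b_im .
\]
So $m$ and $m'$ agree on $\bigvee_{i\notin I_0}b_i$. Only one of them vanishes
at $\uu$, so this join is not in $\uu$. Its complement $\bigvee_{i\in I_0}b_i$
therefore is.
\end{proof}

\begin{ex}
Let $\B$ be the algebra of regular open subsets of the real line. It satisfies
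the $\aleph_1$-chain condition and has no atoms. For any ultrafilter $\uu$, a
maximal disjoint family of non-zero elements outside $\uu$ is therefore a
partition, and none of its finite joins lies in $\uu$. By
Propositions~\ref{gen} and~\ref{chase}, this $\cT(\B)$ is an example for
Corollary~\ref{cormain}.
\end{ex}

For larger $\alpha$ the Boolean algebra has to be chosen with more care. The
next lemma is related to the compact spaces covered by nowhere dense closed
$P$-sets which were constructed in \cite{KMM}.

\begin{lemma}\label{boole}
For every regular $\alpha$ there is a complete Boolean algebra $\B_\alpha\ne0$
which satisfies the $\alpha^+$-chain condition and has no $\alpha$-bounded
ultrafilter.
\end{lemma}

\begin{proof}
Call a subset of $\alpha^+$ \emph{thin} if it is a finite union of sets of
order type at most $\alpha$. For a finite partial function $\sigma$ from
$\alpha^+$ to $\alpha$, a thin set $A$ and $\rho<\alpha$, put
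\[
N(\sigma,A,\rho)=\{\tau:\alpha^+\to\alpha\mid \tau\supset\sigma,\
\tau(i)\ge\rho\text{ for }i\in A\setminus\dom\sigma\}.
\]
These sets generate a topology on the set of all functions $\tau$, in which
they are non-empty, open and closed. Let $\B_\alpha$ be the algebra of regular
open sets. A non-empty intersection of finitely many sets
$N(\sigma_n,A_n,\rho_n)$ contains
$N(\bigcup\sigma_n,\bigcup A_n,\max\rho_n)$. So every non-empty open set
contains one of our sets.

For the chain condition, consider sets $N(\sigma_\xi,A_\xi,\rho_\xi)$ for
$\xi<\alpha^+$. We show that two of them meet. By the $\Delta$-system lemma we
may pass to a subfamily for which $\dom\sigma_\xi=D\sqcup D_\xi$, the $D_\xi$
are pairwise disjoint, and the $\sigma_\xi$ agree on $D$. Passing to a further
subfamily, we may assume that all elements of $D_\xi$ precede those of $D_\eta$
for $\xi<\eta$. It suffices to find $\xi\ne\eta$ with
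$D_\xi\cap A_\eta=\emptyset=D_\eta\cap A_\xi$. Let $\nu$ be the ordinal
consisting of $\omega$ consecutive blocks of type $\alpha$. The set
$\bigcup_{\xi<\nu}A_\xi$ has at most $\alpha$ elements, so it is disjoint from
some $D_\eta$ with $\eta\ge\nu$. If $A_\eta$ met $D_\xi$ for all $\xi<\nu$, it
would contain an increasing sequence of type $\nu$. One of the finitely many
sets making up $A_\eta$ would then contain $\alpha$ terms from each of two
different blocks, so its order type would exceed $\alpha$. Hence
$D_\xi\cap A_\eta=\emptyset$ for some $\xi<\nu$, as required.

Now suppose that $\uu$ is an $\alpha$-bounded ultrafilter. For $i<\alpha^+$,
the value $\tau(i)$ defines a partition into $\alpha$ open and closed sets. As
$\alpha$ is regular, there is $\rho_i<\alpha$ such that
$U_i=\{\tau\mid\tau(i)<\rho_i\}$ lies in $\uu$. Choose a set
$A\subset\alpha^+$ of order type $\alpha$ on which $\rho_i$ has a constant
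value $\rho$. Every non-empty open set contains a set $N(\sigma,A',\rho')$ with
$A'\supset A$ and $\rho'\ge\rho$. A maximal disjoint family of such sets is
therefore a partition, and $\uu$ contains the join of fewer than $\alpha$ of
its members. Pick $i\in A$ outside the domains of their functions $\sigma$.
Each of these members is disjoint from $U_i$, and hence so is their join. This
is impossible, since both belong to $\uu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For each regular $\alpha<\beta$, the algebra $\B_\alpha$ satisfies the
$\beta$-chain condition, so $\cT(\B_\alpha)$ is $\beta$-compactly generated by
Proposition~\ref{gen}. The product $\cT$ of these categories is
$\beta$-compactly generated by the generators of its factors. Each factor
embeds into $\cT$. By Proposition~\ref{chase} and Lemma~\ref{boole}, the factor
$\cT(\B_\alpha)$ does not embed into an $\alpha$-compactly generated category.
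Hence neither does $\cT$.
\end{proof}

\subsection{A small category}

If the role of the Boolean algebra is played by a suitable compact space, no
assumption on generators is needed.

\begin{thm}\label{small}
Over every field $k$ there is an essentially small $k$-linear triangulated
category which has no embedding into any triangulated category with coproducts.
\end{thm}

\begin{proof}
Take $\lambda=\aleph_0$, $\kappa=\aleph_{14}$ and $\B=\{0,1\}$. Let
$\kappa\cup\{\infty\}$ be the one-point compactification of the discrete set
$\kappa$, and let $\Omega=(\kappa\cup\{\infty\})^{\Pts}$. This space is compact
and sequentially compact, and the labellings of $\Pts$ are isolated points of
it. Let $\cU$ be the category of locally constant families of objects and
morphisms of $\cT_0$ over $\Omega$. Finitely many such families are constant on
the pieces of a finite partition into open and closed sets. So the pointwise
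exact triangles make $\cU$ a triangulated category. It has a grid, in which
$\Theta M$ is the constant family and $\theta_{p\gamma}$ is the characteristic
function of $\{z\in\Omega\mid z(p)=\gamma\}$.

Suppose that $G:\cU\to\cS$ is an embedding and that $\cS$ has coproducts. By
Proposition~\ref{grid} there are a morphism $d$ as in \eqref{d} and labellings
$s_0,s_1,\dots$ of $\Pts$ such that $d^{s_n}\neq0$ and the indices $s_n(p)$ are
distinct. Passing to a subsequence, we may assume that the $s_n$ converge in
$\Omega$. Let
\[
r:\coprod_\gamma G\Theta_{p\gamma}Y\longrightarrow G\Theta Y
\]
be the inclusion on the summands $s_n(p)$ with $n$ even, and zero on the
others. Then $rd=G(m)$ for a locally constant function
$m:\Omega\to\cT_0(X,Y)$. Composing with the projection onto $G\Theta_{s_n}Y$
shows that $m(s_n)=d^{s_n}\ne0$ for even $n$, while $m(s_n)=0$ for odd $n$. So
$m$ is not constant near the limit of the $s_n$, a contradiction.
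\end{proof}

\end{document}
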